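\documentclass[a4paper, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsfonts}
\usepackage{geometry}
\usepackage{hyperref}

\title[K-theory without conditional expectations]{The K-theory of Fundamental C*-algebras without Conditional Expectations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ed}{\mathrm{E}}
\newcommand{\Ve}{\mathrm{V}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
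\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ot}{\otimes}
\newcommand{\omax}{\otimes_{\max}}
\newcommand{\rev}{\overline}
\newcommand{\col}[2]{\begin{pmatrix}#1\\#2\end{pmatrix}}
\begin{document}

\begin{abstract}
We prove that the K-theory of the full fundamental C*-algebra of an arbitrary graph of C*-algebras fits into a six-term exact sequence of Pimsner type. No conditional expectation is needed, and there is no nuclearity, separability or finiteness assumption. For amalgamated free products this proves Cuntz's conjecture in K-theory. We also show that the two bivariant sequences, which Fima and Germain established using conditional expectations, are false without them. Both fail for a finite tree of nuclear C*-algebras satisfying the UCT, the contravariant one already in K-homology. A second example shows that their E-theory analogues fail too.
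\end{abstract}

\maketitle

\section{Introduction}

In 1982 J. Cuntz conjectured that the K-theory of a full amalgamated free product $A_1*_BA_2$ is related to that of $A_1$, $A_2$ and $B$ by a Mayer--Vietoris sequence \cite{Cu82}. He proved this when the factors retract onto $B$. M. Pimsner obtained such sequences, in both variables of KK-theory, for crossed products by groups acting on trees \cite{Pi86}. E. Germain studied the bivariant form of the problem by comparing the free product with a mapping cone \cite{Ge97a,Ge97b}, and Eilers, Loring and Pedersen verified further cases of the conjecture \cite{ELP99}.

The most general results so far are of two kinds. K. Thomsen proved the sequences in KK-theory when $B$ is finite dimensional, and in E-theory, hence in K-theory, under hypotheses which cover nuclear $B$ and inclusions with conditional expectations \cite{Th03}. P. Fima and E. Germain proved both KK-theory sequences whenever there are conditional expectations, first for amalgamated free products \cite{FG20} (see \cite{Ha19} for another proof) and then for the fundamental C*-algebra of a finite graph of separable C*-algebras \cite{FG18}. The latter construction, due to Fima and Freslon \cite{FF14}, contains amalgamated free products and HNN extensions. Its full version makes sense for arbitrary inclusions, and so do the sequences. In this paper we determine whether they remain exact in that generality.

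Sections $2$ and $3$ are devoted to the boundary map. In \cite{FG18} it comes from a Hilbert module over the edge algebra, which is not available here. We use instead the following observation. Every class in $K_1(A_1*_BA_2)$ is represented by a product $yx$ of a rectangular matrix $y$ over $A_2$ and a rectangular matrix $x$ over $A_1$. The range of $x$ and the kernel of $y$ are then complementary, and the Hahn--Banach theorem provides a hermitian matrix \emph{over $B$} which is positive on the former and negative on the latter. Its positive spectral projection gives the required class in $K_0(B)$. The first step is Higman's linearization \cite{Hi40}, which Waldhausen used for amalgamated free products of rings \cite{Wa78}. The second is close in spirit to the separation of graphs by quadratic forms in control theory \cite{MT93}.

Section $4$ contains the main theorem. Let $(\Gr,A_p,B_e)$ be \emph{any} graph of unital C*-algebras, with vertex set $\Ve$, set of positive edges $\Ed^+$ and full fundamental C*-algebra $P$. Then the following sequence is exact (Theorem \ref{ThmMain}):
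$$\begin{array}{ccccc}
\bigoplus_{e\in \Ed^+}K_0(B_e)&\xrightarrow{\sum s_{e*}-r_{e*}}&\bigoplus_{p\in \Ve}K_0(A_p)&\longrightarrow&K_0(P)\\[3pt]
\uparrow&&&&\downarrow\\
K_1(P)&\longleftarrow&\bigoplus_{p\in \Ve}K_1(A_p)&\xleftarrow{\sum s_{e*}-r_{e*}}&\bigoplus_{e\in \Ed^+}K_1(B_e).
\end{array}$$
For a finite graph of separable algebras one may replace $K_*(-)$ by $KK_*(C,-)$, where $C$ is any separable C*-algebra satisfying the universal coefficient theorem (UCT).

In section $5$ we show that the bivariant theorem of \cite{FG18} does not survive the removal of the conditional expectations. We construct a tree with three vertices, all of whose algebras are nuclear and satisfy the UCT, for which the sequence in $KK(-,\CC)$ is not exact, nor is the sequence in $KK(C,-)$ for a suitable separable $C$ (Theorem \ref{ThmKK}). In particular Thomsen's theorem for nuclear $B$ cannot be lifted from E-theory to KK-theory. For general $B$ the E-theory sequences fail as well (Theorem \ref{ThmE}). These examples use spectral gaps in tensor products, a method which goes back to Skandalis \cite{Sk88,Sk91} (see also \cite{HLS02}). We do not decide whether the covariant sequence is exact for a nuclear $C$ failing the UCT, should such an algebra exist.

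Section $6$ gives a few consequences, among them that a full amalgamated free product of nuclear C*-algebras satisfying the UCT may fail the UCT.

\section{Preliminaries}

\subsection{Notations and conventions}
Separability is assumed only for the arguments of $KK$ and $E$. We write $\ot$ for the minimal tensor product, $\widetilde X$ for the C*-algebra $X$ with a new unit adjoined, $\rev X$ for its complex conjugate, and $SX=C_0((-1,1),X)$. Our reference for K-theory and KK-theory is \cite{Bl98}.

A rectangular matrix $x$ over a unital C*-algebra is left invertible if and only if $x^*x$ is invertible. This property does not change under unital inclusions. When it holds, the range projection
$$R(x)=x(x^*x)^{-1}x^*$$
has its entries in the same algebra and depends continuously on $x$.

For $X$ unital we use the following description of the isomorphism $\tau:K_0(SX)\to K_1(X)$ \cite[Theorem 8.2.2]{Bl98}. Let $f:[-1,1]\to M_m(X)$ be a path of projections with $f(\pm1)=1_n\oplus0$. Choose a continuous path of left invertible $w(t)\in M_{m,n}(X)$ with $R(w(t))=f(t)$ and $w(-1)=\binom{1_n}{0}$. Then $w(1)=\binom g0$ with $g\in GL_n(X)$, and $\tau([f]-[1_n])=[g]$.

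\subsection{Some homotopies}

The first lemma is the form of Higman's trick that we need.

\begin{lemma}\label{LemLin}
Let $X$ be a unital C*-algebra and $\cV\subset X$ a linear subspace which contains $1$ and generates a dense subalgebra.
\begin{enumerate}
\item Every class in $K_1(X)$ contains an invertible matrix with entries in $\cV$.
\item If two such matrices have the same class then, after adding identity blocks, they are joined by a polygonal path of invertible matrices with entries in $\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_0$ be the algebra generated by $\cV$. A \emph{realization} of $g\in M_n(X_0)$ is an expression $g=a-bd^{-1}c$, where $a,b,c,d$ are matrices over $\cV$ and $d$ is upper triangular with diagonal entries $1$. A product $g_0g_1\cdots g_k$ of elements of $M_n(\cV)$, with $k\geq1$, has one: take $a=0$, $b=(-g_0,0,\dots,0)$, let $c$ be the column $(0,\dots,0,g_k)$, and let $1-d$ be the $k\times k$ block matrix with $g_1,\dots,g_{k-1}$ just above the diagonal and zeros elsewhere. Finitely many realizations can be given the same $c$ and $d$, by stacking the $c$'s, taking the direct sum of the $d$'s and completing the $b$'s with zeros. Since $a-bd^{-1}c$ is linear in $(a,b)$, every $g\in M_n(X_0)$ has a realization. We have
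\begin{equation}\label{EqSchur}
\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}1&bd^{-1}\\0&1\end{pmatrix}\begin{pmatrix}g&0\\c&d\end{pmatrix}.
\end{equation}
If $g$ is invertible, the segment from the last factor to $g\oplus1$ consists of invertible matrices. So the left hand side is invertible and has the class of $g$. As $X_0$ is dense, this proves $(1)$.

For $(2)$, after adding identity blocks the two matrices are joined by a polygonal path in some $GL_n(X)$ with vertices $g_0,\dots,g_m\in M_n(X_0)$. Choose realizations $g_k=a_k-b_kd^{-1}c$ with common $c,d$ and with $b_0=b_m=0$. By \eqref{EqSchur} and linearity in $(a,b)$, the polygonal path with vertices $\left(\begin{smallmatrix}a_k&b_k\\c&d\end{smallmatrix}\right)$ consists of invertible matrices. Its endpoints are joined to $g_0\oplus1$ and $g_m\oplus1$ by segments of invertible matrices over $\cV$.
\end{proof}

Let $x\in M_{N,n}(X)$ and $y\in M_{n,N}(X)$ be such that $yx$ is invertible. Then $x$ and $y^*$ are left invertible. Let
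$$p_1=R(x)\quad\text{and}\quad p_2=1-R(y^*)$$
be the projections onto the range of $x$ and the kernel of $y$. We say that a self-adjoint $h\in M_N(X)$ \emph{separates} $(x,y)$ if, for some $\varepsilon>0$,
$$p_1hp_1\geq\varepsilon p_1\quad\text{and}\quad p_2hp_2\leq-\varepsilon p_2 .$$
This condition is convex in $h$ and open in $(x,y)$.

\begin{lemma}\label{LemSign}
If $h$ separates $(x,y)$ then $h$ is invertible, and its spectral projection $q=\chi_{(0,\infty)}(h)$ has the following properties.
\begin{enumerate}
\item $y(q+s(1-q))x$ is invertible for all $s\in[0,1]$.
\item $qx$ and $qy^*$ are left invertible, and $R(qx)=R(qy^*)=q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent $X$ faithfully and unitally on a Hilbert space $H$ and put $L=p_2H^N=\ker y$. We use two remarks.

(a) Since $y$ is onto, for any operator $z:H^n\to H^N$ the map $(\xi,\eta)\mapsto z\xi+\eta$ from $H^n\oplus L$ to $H^N$ is bijective if and only if $yz$ is.

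(b) An operator $\left(\begin{smallmatrix}a&b\\b^*&-d\end{smallmatrix}\right)$ with $a$ and $d$ positive and invertible is invertible, because its Schur complement $-d-b^*a^{-1}b$ is.

By (a), $G(\xi,\eta)=x\xi+\eta$ defines an invertible operator. By (b), $G^*hG$ is invertible. Hence $h$ is invertible. For $s,t\in[0,1]$ put
$$c_s=q+s(1-q),\qquad d_t=tq+(1-q),\qquad G_{s,t}(\xi,\eta)=c_sx\xi+d_t\eta .$$
We have $c_shc_s\geq h\geq d_thd_t$, so (b) also applies to $G_{s,t}^*hG_{s,t}$. Thus $G_{s,t}$ is left invertible. Its range projection is norm continuous in $(s,t)$ and equals $1$ at $(1,1)$. Therefore every $G_{s,t}$ is invertible.

Taking $t=1$ and using (a) we get $(1)$. In particular $yqx$ is invertible, so $qx$ and $qy^*$ are left invertible. Taking $s=t=0$ we get $qxH^n=qH^N$, that is, $R(qx)=q$. It follows that $y$ is injective on $qH^N$. So $\ker(yq)=\ker q$ and $R(qy^*)=q$.
\end{proof}

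\subsection{Fundamental C*-algebras}

Given inclusions of C*-algebras $B\subset A_1$ and $B\subset A_2$, we denote by $A_1*_BA_2$ their full amalgamated free product, i.e.\ their pushout. The universal properties give
\begin{equation}\label{EqUniv}
(A_1*_BA_2)^\sim=\widetilde A_1*_{\widetilde B}\widetilde A_2,\qquad (A_1*_BA_2)\ot Y=(A_1\ot Y)*_{B\ot Y}(A_2\ot Y).
\end{equation}
We only need the second identity for unital inclusions and $Y=M_N(\CC)$ or $Y=C(\mathbb T)$. The next lemma is known (compare \cite{Bl78,DK19}). We include its proof because it is the one special feature of the full norm on which our argument depends.

\begin{lemma}\label{LemStates}
Suppose that the inclusions are unital. Two states $\omega_1$ of $A_1$ and $\omega_2$ of $A_2$ which agree on $B$ have a common extension to a state of $A_1*_BA_2$.
\end{lemma}

\begin{proof}
Every unital representation of $B$ is a direct summand of the restriction of a unital representation of $A_i$: decompose it into cyclic ones and extend the corresponding states. Let $(H_0,\xi)$ be the GNS construction of $\omega_1|_B=\omega_2|_B$. As representations of $B$, the GNS spaces of $\omega_1$ and $\omega_2$ have the form $H_0\oplus H_1$ and $H_{-1}\oplus H_0$, with cyclic vector $\xi$ in both cases. Choose recursively representations $H_2,H_3,\dots$ and $H_{-2},H_{-3},\dots$ of $B$ so that the action of $B$ on $H_k\oplus H_{k+1}$ extends to $A_1$ for $k$ even and to $A_2$ for $k$ odd. Then $A_1$ and $A_2$ act on $\bigoplus_{k\in\Z}H_k$ and the two actions agree on $B$. The vector state of $\xi$ is the required extension.
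\end{proof}

In particular every state of $A_i$ extends, so $A_i$ embeds in $A_1*_BA_2$. By \eqref{EqUniv} this is also true without units.

We follow \cite{FF14,FG18} for graphs of C*-algebras. Let $\Gr$ be a connected graph in the sense of Serre, of any cardinality and with at least one edge. Its vertex and edge sets are $\Ve$ and $\Ed$. An edge $e$ has a source $s(e)$, an opposite $\rev e\neq e$ and a range $r(e)=s(\rev e)$. The set $\Ed^+$ contains exactly one edge of each pair $\{e,\rev e\}$. A \emph{graph of C*-algebras} $(\Gr,A_p,B_e)$ consists of unital C*-algebras $A_p$ ($p\in\Ve$) and $B_e=B_{\rev e}$ ($e\in\Ed$) together with unital embeddings $s_e:B_e\to A_{s(e)}$. We put $r_e=s_{\rev e}$. Fix a maximal subtree $\T$. The \emph{full fundamental C*-algebra} $P$ is the universal unital C*-algebra generated by unital copies of the $A_p$ and by unitaries $u_e$ subject to
$$u_{\rev e}=u_e^*,\qquad u_e^*s_e(b)u_e=r_e(b)\quad(b\in B_e),\qquad u_e=1\quad(e\text{ in }\T).$$

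Ueda showed that an HNN extension is a corner of an amalgamated free product \cite{Ue08}. The same idea applies to all the edges at once, and this replaces induction on the graph. Let $(\epsilon_{ef})$ be the matrix units of $\K(\ell^2\Ed)$ and consider the $c_0$-direct sums
$$\cB=\bigoplus_{e\in\Ed}B_e,\qquad \cA_1=\bigoplus_{p\in\Ve}A_p\ot\K(\ell^2(s^{-1}(p))),\qquad \cA_2=\bigoplus_{e\in\Ed^+}B_e\ot\K(\ell^2\{e,\rev e\}).$$
We embed $\cB$ in $\cA_1$ and $\cA_2$ by sending an element $b$ of the summand indexed by $e$ to $s_e(b)\ot\epsilon_{ee}$ and $b\ot\epsilon_{ee}$ respectively.

\begin{proposition}\label{PropMorita}
There is an isomorphism $\phi:\cA_1*_\cB\cA_2\to P\ot\K(\ell^2\Ed)$ which is the obvious map on $\cA_1$.
\end{proposition}

\begin{proof}
On $\cA_2$ put $\phi(b\ot\epsilon_{ee})=s_e(b)\ot\epsilon_{ee}$ and $\phi(b\ot\epsilon_{e\rev e})=s_e(b)u_e\ot\epsilon_{e\rev e}$ for $e\in\Ed$. The relations of $P$ show that this is a $*$-homomorphism, and it agrees on $\cB$ with the obvious map on $\cA_1$. So $\phi$ is well defined. Its image contains $1\ot\epsilon_{ef}$ when $s(e)=s(f)$, and $1\ot\epsilon_{e\rev e}$ when $e$ is in $\T$. As $\T$ is connected and contains every vertex, the image contains all the $1\ot\epsilon_{ef}$. It follows that $\phi$ is onto.

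Let $\rho$ be a non-degenerate representation of $\cA_1*_\cB\cA_2$ on $H$. The units of the summands of $\cB$ give a decomposition $H=\bigoplus_{e\in\Ed}H_e$. The matrix units of $\cA_1$ identify all the $H_e$ such that $s(e)=p$ with a single space $H_p$, on which $A_p$ acts. The element $1\ot\epsilon_{e\rev e}$ of $\cA_2$ then gives a unitary $w_e:H_{r(e)}\to H_{s(e)}$ with $w_{\rev e}=w_e^*$ and $w_e^*s_e(b)w_e=r_e(b)$. Since $\T$ is a tree, we can identify all the $H_p$ with one space in such a way that $w_e=1$ for $e$ in $\T$. We obtain a representation $\sigma$ of $P$ such that $\rho\simeq(\sigma\ot\mathrm{id})\circ\phi$. Hence $\phi$ is injective.
\end{proof}

\section{Boundary maps}

In this section $B\subset A_1,A_2$ are unital inclusions and $P=A_1*_BA_2$. As in \cite{Ge97a,FG20} we consider the algebra
$$D=\{f\in SP\,:\,f(t)\in A_1\text{ for }t\leq0,\ f(t)\in A_2\text{ for }t\geq0,\ f(0)\in B\}$$
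and the inclusion $j:D\to SP$. Our aim is to construct a map $\beta:K_1(P)\to K_0(D)$. The boundary map will be its composition with evaluation at $0$.

\begin{definition}
An \emph{admissible pair} $(x,y)$ consists of $x\in M_{N,n}(A_1)$ and $y\in M_{n,N}(A_2)$, for some $n,N\geq1$, such that $yx\in GL_n(P)$. It is \emph{tight} if $R(x)=R(y^*)$ and this projection belongs to $M_N(B)$.
\end{definition}

Let $(x,y)$ be tight, and put $q=R(x)$ and $z=y^*(yy^*)^{-1}\in M_{N,n}(A_2)$. Then $R(z)=q$ and $z(yx)=x$. The matrices
$$w(t)=\col{|t|1_n}{(1-|t|)x}\quad(-1\leq t\leq0),\qquad w(t)=\col{t1_n}{(1-t)z}\quad(0<t\leq1)$$
are left invertible. The function $f_{x,y}(t)=R(w(t))$ is continuous, takes the value $0_n\oplus q$ at $0$ and the value $1_n\oplus0$ at $\pm1$. It is therefore a projection in $M_{n+N}(\widetilde D)$, which depends continuously on the tight pair. We set
$$[x,y]=[f_{x,y}]-[1_n]\in K_0(D).$$

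\begin{lemma}\label{LemTight}
The following holds.
\begin{enumerate}
\item $\tau j_*[x,y]=[yx]$ in $K_1(P)$ for every tight pair $(x,y)$.
\item Every element of $K_0(D)$ is of the form $[x,y]$ for a tight pair $(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$. The path equal to $w(t)$ for $t\leq0$ and to $w(t)yx$ for $t>0$ is continuous, since $z(yx)=x$. It has range projection $f_{x,y}$ and goes from $\binom{1_n}0$ to $\binom{yx}0$.

$(2)$. Write the element as $[f]-[1_n]$, where $n\geq1$ and $f\in M_N(\widetilde D)$ is a projection with $f(\pm1)=1_n\oplus0$. A path of projections is implemented by a path of unitaries. So there are continuous paths of isometries $v_1:[-1,0]\to M_{N,n}(A_1)$ and $v_2:[0,1]\to M_{N,n}(A_2)$ with $v_i(t)v_i(t)^*=f(t)$ and $v_1(-1)=v_2(1)=\binom{1_n}0$. The pair $x=v_1(0)$, $y=v_2(0)^*$ is tight, and $z=v_2(0)$. For $s\in[0,1]$ put
$$f_s(t)=R\col{s|t|1_n}{s(1-|t|)v_i(0)+(1-s)v_i(t)},$$
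with $i=1$ for $t\leq0$ and $i=2$ for $t\geq0$. The column is left invertible, because its upper block is invertible when $st\neq0$ and its lower block is an isometry when $st=0$. Moreover $f_s(0)=0_n\oplus f(0)$, and $f_s(-1)=f_s(1)$ is a scalar matrix. Hence $(f_s)$ is a homotopy of projections in $M_{n+N}(\widetilde D)$ from $0_n\oplus f$ to $f_{x,y}$.
\end{proof}

The next proposition takes the place of the conditional expectations.

\begin{proposition}\label{PropSep}
Every admissible pair $(x,y)$ is separated by an element $h$ of $M_N(B)$.
\end{proposition}

\begin{proof}
Recall that $p_1=R(x)\in M_N(A_1)$ and $p_2=1-R(y^*)\in M_N(A_2)$. We have $p_1\neq0$. If $p_2=0$ take $h=1$. Otherwise the sets
$$\Sigma_i=\{\omega|_{M_N(B)}\,:\,\omega\text{ is a state of }M_N(A_i)\text{ with }\omega(p_i)=1\},\qquad i=1,2,$$
are non-empty, convex and weak* compact.

Suppose that they meet. By Lemma \ref{LemStates} and \eqref{EqUniv}, there is a state $\omega$ of $M_N(P)$ with $\omega(1-p_1)=\omega(1-p_2)=0$. The element $k=x(yx)^{-1}y$ of $M_N(P)$ satisfies $kp_1=p_1$ and $kp_2=0$, so that
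$$1=(1-k)(1-p_1)+k(1-p_2).$$
The Cauchy--Schwarz inequality gives $\omega(1)=0$, which is absurd.

Thus $\Sigma_1\cap\Sigma_2=\emptyset$. By the Hahn--Banach theorem a self-adjoint $h\in M_N(B)$ strictly separates these two sets. After subtracting a scalar, we have $\omega(h)\geq\varepsilon$ on $\Sigma_1$ and $\omega(h)\leq-\varepsilon$ on $\Sigma_2$ for some $\varepsilon>0$. Every state $\psi$ of $p_iM_N(A_i)p_i$ gives an element $\psi(p_i\cdot p_i)$ of $\Sigma_i$. Hence $p_1hp_1\geq\varepsilon p_1$ and $p_2hp_2\leq-\varepsilon p_2$.
\end{proof}

Let $(x,y)$ be admissible and let $h\in M_N(B)$ separate it. By Lemma \ref{LemSign}, applied in $P$, the element $h$ is invertible. So $q=\chi_{(0,\infty)}(h)$ belongs to $M_N(B)$, and the same lemma shows that $(qx,yq)$ is a tight pair. Define
$$\beta(x,y)=[qx,yq]\in K_0(D).$$
The possible choices of $h$ form a convex set on which $q$ varies continuously, so $\beta(x,y)$ does not depend on $h$. One and the same $h$ separates all the pairs near $(x,y)$, so $\beta$ is constant along continuous paths of admissible pairs.

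\begin{proposition}\label{PropBeta}
There is a unique map $\beta:K_1(P)\to K_0(D)$ such that $\beta([yx])=\beta(x,y)$ for all admissible pairs. It is surjective and $\tau\circ j_*\circ\beta=\mathrm{id}$.
\end{proposition}

\begin{proof}
Let $\cV$ be the linear span of $\{a_2a_1:a_i\in A_i\}$. It contains $A_1$ and $A_2$, so Lemma \ref{LemLin} applies to it. The invertible matrices over $\cV$ are exactly the products $yx$ of admissible pairs. Hence every class of $K_1(P)$ is of the form $[yx]$. We have to show that $\beta(x,y)$ depends only on this class.

First, $\beta(x,y)$ is unchanged if we insert zero rows in $x$ and the corresponding zero columns in $y$. Indeed, we may complete $h$ by $-1$ on the new coordinates, which only adds a zero block to $f_{qx,yq}$.

Second, let $(x,y)$ and $(x',y')$ be admissible and suppose that the segment from $yx$ to $y'x'$ lies in $GL_n(P)$. This includes the case $yx=y'x'$. As $s$ runs through $[0,1]$, the three paths of admissible pairs
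$$\left(\col{x}{sx'},\ (y,\,0)\right),\qquad\left(\col{x}{x'},\ ((1-s)y,\,sy')\right),\qquad\left(\col{(1-s)x}{x'},\ (0,\,y')\right)$$
show, together with the first point, that $\beta(x,y)=\beta(x',y')$.

Third, $\beta(x\oplus1,y\oplus1)=\beta(x,y)$. Indeed $h\oplus1$ separates the new pair, which gives $\beta(x\oplus1,y\oplus1)=\beta(x,y)+[1,1]$, and the class $[1,1]$ comes from $K_0(S\CC)=0$.

By Lemma \ref{LemLin}$(2)$, the last two points show that $\beta$ is well defined on $K_1(P)$. By Lemmas \ref{LemTight}$(1)$ and \ref{LemSign}$(1)$,
$$\tau j_*\beta(x,y)=[yqx]=[yx].$$
Finally, a tight pair $(x,y)$ is separated by $h=2R(x)-1$, so that $\beta(x,y)=[x,y]$. Surjectivity now follows from Lemma \ref{LemTight}$(2)$.
\end{proof}

\begin{remark}
Evaluating at $0$, we find that the boundary map $K_1(P)\to K_0(B)$ is given by
$$[yx]\longmapsto[\chi_{(0,\infty)}(h)]-[1_n],$$
where $h$ is any matrix over $B$ which separates $(x,y)$.
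\end{remark}

\section{The exact sequence}

The definitions of $D$ and $j$ make sense for non-unital inclusions as well.

\begin{theorem}\label{ThmCone}
For arbitrary inclusions of C*-algebras $B\subset A_1,A_2$, the map $j:D\to S(A_1*_BA_2)$ induces isomorphisms on $K_0$ and $K_1$.
\end{theorem}

\begin{proof}
Suppose first that the inclusions are unital. By Proposition \ref{PropBeta}, $\beta$ is bijective with inverse $\tau j_*$. So $j_*$ is an isomorphism on $K_0$. By \eqref{EqUniv}, tensoring the three algebras with $C(\mathbb T)$ replaces $j$ by $j\ot\mathrm{id}$. The natural decomposition $K_0(X\ot C(\mathbb T))=K_0(X)\oplus K_1(X)$ then gives the result for $K_1$.

In general put $P=A_1*_BA_2$, and let $j':D'\to S\widetilde P$ be the map associated with $\widetilde B\subset\widetilde A_1,\widetilde A_2$. It restricts to $j$ on the ideal $D$ and induces the identity from $D'/D=S\CC$ to $S\widetilde P/SP=S\CC$. We conclude by the Five Lemma.
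\end{proof}

\begin{theorem}\label{ThmMain}
Let $(\Gr,A_p,B_e)$ be any graph of C*-algebras, $P$ its full fundamental C*-algebra and $\pi_p:A_p\to P$ the canonical maps. For $F_*=K_*$ there is a long exact sequence, natural in the algebras,
$$\longrightarrow\bigoplus_{e\in\Ed^+}F_*(B_e)\xrightarrow{\sum s_{e*}-r_{e*}}\bigoplus_{p\in\Ve}F_*(A_p)\xrightarrow{\sum\pi_{p*}}F_*(P)\longrightarrow\bigoplus_{e\in\Ed^+}F_{*+1}(B_e)\longrightarrow$$
If $\Gr$ is finite and the algebras are separable, the same holds for $F_*=KK_*(C,-)$, where $C$ is any separable C*-algebra satisfying the UCT.
\end{theorem}

\begin{proof}
Let $D$ and $j$ be associated with the inclusions $i_k:\cB\to\cA_k$ of Proposition \ref{PropMorita}. By Theorem \ref{ThmCone}, $F_*(j)$ is an isomorphism. For $KK_*(C,-)$ this uses the naturality of the UCT sequence \cite{RS87} and the Five Lemma. Evaluation at $0$ gives an extension
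\begin{equation}\label{EqExt}
0\to C_0((-1,0),\cA_1)\oplus C_0((0,1),\cA_2)\to D\to\cB\to0,
\end{equation}
with completely positive section $b\mapsto(1-|t|)b$. Restriction to the two half intervals maps it to the mapping cone extensions of $i_1$ and $i_2$, with opposite orientations. So its connecting map is $(i_{1*},-i_{2*})$, up to a global sign. Using $j$, $\phi$ and stability to replace $F_{*+1}(D)$ by $F_*(P)$, we get a natural long exact sequence
\begin{equation}\label{EqMV}
\to F_*(\cB)\xrightarrow{(i_{1*},-i_{2*})}F_*(\cA_1)\oplus F_*(\cA_2)\to F_*(P)\to F_{*+1}(\cB)\to
\end{equation}
in which the middle arrow is induced by the restrictions of $\phi$.

By stability and additivity we have $F_*(\cB)=\bigoplus_{\Ed}F_*(B_e)$, $F_*(\cA_1)=\bigoplus_\Ve F_*(A_p)$ and $F_*(\cA_2)=\bigoplus_{\Ed^+}F_*(B_e)$. For $z=(z_e)_{e\in\Ed}$,
$$i_{1*}(z)=\sum_{e\in\Ed}s_{e*}(z_e),\qquad i_{2*}(z)=(z_e+z_{\rev e})_{e\in\Ed^+}.$$
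Thus $i_{2*}$ is onto. Its kernel $\{z:z_{\rev e}=-z_e\}$ is a copy of $\bigoplus_{\Ed^+}F_*(B_e)$, on which $i_{1*}$ is $\sum s_{e*}-r_{e*}$. The groups $\ker i_{2*}$, $F_*(\cA_1)\oplus0$ and $F_*(P)$ form a subcomplex of \eqref{EqMV}. The quotient complex consists of the isomorphisms $F_*(\cB)/\ker i_{2*}\to F_*(\cA_2)$, so it is exact. Hence the subcomplex is exact, and it is the sequence of the statement.
\end{proof}

\begin{remark}\label{RmkAllC}
The UCT was used only to see that $KK_*(C,j)$ is bijective. If $j$ is a KK-equivalence, the proof applies to every separable $C$.
\end{remark}

\section{Counterexamples}

\subsection{The case of KK-theory}

The two complexes in the next theorem involve no boundary map. So no choice of boundary maps can make the corresponding six-term sequences exact.

\begin{theorem}\label{ThmKK}
There is a finite tree of C*-algebras, whose vertex and edge algebras are separable, nuclear and satisfy the UCT, with the following properties.
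\begin{enumerate}
\item The complex $KK(P,\CC)\to\bigoplus_{\Ve}KK(A_p,\CC)\to\bigoplus_{\Ed^+}KK(B_e,\CC)$ is not exact.
\item For some separable $C$, the complex $\bigoplus_{\Ed^+}KK(C,B_e)\to\bigoplus_\Ve KK(C,A_p)\to KK(C,P)$ is not exact.
\end{enumerate}
\end{theorem}

The example is built from projective representations of $\Z^2\rtimes\mathbb F_2$. Their rigidity was exploited by Nicoara, Popa and Sasyk \cite{NPS07}, and by Ioana, Spaas and Wiersma to disprove lifting properties \cite{ISW20}. Lemma \ref{LemGap} below is a version of their argument.

For a quadruple of unitaries $W=(W_1,\dots,W_4)$ put $\Delta(W)=\sum_k(1-W_k)^*(1-W_k)$. Given $\mu\in\mathbb T$, we call $W$ a \emph{$\mu$-system} if $W_2W_1=\mu W_1W_2$ and
$$W_3W_1W_3^*=W_1,\quad W_3W_2W_3^*=W_1^2W_2,\quad W_4W_1W_4^*=W_1W_2^2,\quad W_4W_2W_4^*=W_2 .$$
If $W$ is a $\mu$-system on $H$ and $W'$ is a $\nu$-system on $H'$, then $W\ot\rev{W'}=(W_k\ot\rev{W'_k})_k$ is a $\mu\rev\nu$-system. We identify $H\ot\rev H$ with the Hilbert--Schmidt operators on $H$, so that $W\ot\rev W$ acts by conjugation.

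A $1$-system is a unitary representation of $\Z^2\rtimes\mathbb F_2$, where $\mathbb F_2$ is the finite index subgroup of $SL_2(\Z)$ freely generated by $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. The pair $(\Z^2\rtimes\mathbb F_2,\Z^2)$ has property (T) (see \cite{Bu91} and \cite[Section 4.2]{BHV08}). As $\Z^2$ is normal, this gives a constant $c>0$ such that, for every $1$-system $W$,
\begin{equation}\label{EqT}
\Delta(W)\geq c(1-\Pi),
\end{equation}
where $\Pi$ is the projection onto the vectors fixed by $W_1$ and $W_2$.

\begin{lemma}\label{LemGap}
Let $W$ be a $\mu$-system.
\begin{enumerate}
\item If $\mu\neq1$ then $\Delta(W)\geq c/8$.
\item If $\mu$ is not a root of unity then $\Delta(W\ot\rev W)\geq c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection associated with the $1$-system $W\ot\rev W$.

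$(1)$. Let $\xi$ be a unit vector and $\zeta=\xi\ot\rev\xi$ the projection onto $\CC\xi$. The operator $\Pi\zeta$ lies in the closed convex hull of the $\Z^2$-orbit of $\zeta$, so it is positive and has trace at most $1$. Its eigenspaces are invariant under $W_1$ and $W_2$, hence have dimension at least $2$. Thus its eigenvalues are at most $1/2$ and $\|\Pi\zeta\|_2^2\leq1/2$. By \eqref{EqT},
$$\frac c2\leq\sum_k\|W_k\xi\ot\rev{W_k\xi}-\xi\ot\rev\xi\|^2\leq4\sum_k\|W_k\xi-\xi\|^2=4\langle\Delta(W)\xi,\xi\rangle .$$

$(2)$. A non-zero Hilbert--Schmidt operator commuting with $W_1$ and $W_2$ would give a subspace of some finite dimension $d\geq1$ invariant under both. Taking determinants we would get $\mu^d=1$. So $\Pi=0$ and \eqref{EqT} applies.
\end{proof}

\textbf{The tree.} Fix $\lambda=e^{2\pi i\theta}$ with $\theta$ irrational. For $n\geq1$ choose a primitive $2^n$-th root of unity $\lambda_n$, in such a way that $\lambda_n\to\lambda$. Let $H_n$ be a Hilbert space of dimension $d=2^n$. The algebra $\LL(H_n)$ is the universal C*-algebra generated by two unitaries $W_1^{(n)},W_2^{(n)}$ subject to $W_1^d=W_2^d=1$ and $W_2W_1=\lambda_nW_1W_2$. The pairs $(W_1,W_1^2W_2)$ and $(W_1W_2^2,W_2)$ satisfy the same relations, so they are conjugate to $(W_1,W_2)$ by unitaries $W_3^{(n)}$ and $W_4^{(n)}$. We obtain a $\lambda_n$-system $W^{(n)}$ on $H_n$.

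Put $H=\bigoplus_nH_n$, $W_k=\bigoplus_nW_k^{(n)}$ and $\K=\K(H)$. Modulo $\K$, the quadruple $W$ is a $\lambda$-system. Let
$$T_0=C^*(\K,W_1,W_2),\qquad T_1=C^*(T_0,W_3),\qquad T_2=C^*(T_0,W_4).$$
Then $T_0/\K$ is the irrational rotation algebra $A_\theta$. For $i=1,2$, the algebra $T_i/\K$ is a quotient of a crossed product $A_\theta\rtimes\Z$. The non-zero powers of the automorphism act non-trivially on $K_1(A_\theta)=\Z^2$, so they are outer and the crossed product is simple \cite{Ki81}. Hence $T_i/\K\simeq A_\theta\rtimes\Z$.

Choose an isometry $v\in\LL(H)$ with $vH_n\subset H_{n+1}$ for all $n$. Its image in the Calkin algebra is a proper isometry, so $C^*(v)\cap\K=0$ by Coburn's theorem. Inside $\LL(H)\oplus\LL(H)$ put $J=\K\oplus\K$ and $\widehat T_i=\{(t,t):t\in T_i\}+J$. Our tree has three vertices and is given by the inclusions
$$A_1=\widehat T_1\ \supset\ \widehat T_0\ \subset\ A_2=\widehat T_2\ \supset\ J+\CC1\ \subset\ A_3=J+(C^*(v)\oplus\CC1).$$
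Each of these five algebras contains $J$ as an ideal, with quotient $A_\theta$, $A_\theta\rtimes\Z$ or a separable type I algebra. So they are all separable and nuclear, and they satisfy the UCT \cite{RS87}. Let $P$ be the full fundamental C*-algebra. Fix a rank one projection $q\in\K$ and put $q_+=(q,0)\in J\subset P$.

\begin{proposition}\label{PropSquare}
We have $[q_+\ot\rev{q_+}]=0$ in $K_0(P\ot\rev P)$.
\end{proposition}

\begin{proof}
The algebra $J$ lies in both edge algebras and is an ideal in each vertex algebra, so it is an ideal of $P$. The defining inclusions give a representation of $P$ on two copies $H^+\oplus H^-$ of $H$, which is faithful on $J$. Adding a faithful unital representation of $P/J$ on a space $H'$, we represent $P$ faithfully on
$$\mathcal H=\bigoplus_nH_n^+\oplus\bigoplus_nH_n^-\oplus H' .$$
Then $P\ot\rev P$ acts faithfully on $\mathcal H\ot\rev{\mathcal H}$. The unitaries $\widehat W_k=(W_k,W_k)\in P$ preserve this decomposition. They form a $\lambda_n$-system on $H_n^\pm$ and a $\lambda$-system on $H'$.

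The element $\Delta=\Delta(\widehat W\ot\rev{\widehat W})$ of $P\ot\rev P$ is block diagonal. The numbers $\lambda,\lambda_1,\lambda_2,\dots$ are distinct, so Lemma \ref{LemGap} gives $\Delta\geq c/8$ on every block except the blocks $H_n^a\ot\rev{H_n^b}$, with $a,b\in\{+,-\}$. On such a block we have a $1$-system. Since $W_1^{(n)}$ and $W_2^{(n)}$ generate $\LL(H_n)$, the range of $\Pi$ is spanned by the unit vector $\xi_n^{ab}=2^{-n/2}1_{H_n}$, and $\Delta\xi_n^{ab}=0$. By \eqref{EqT} the spectrum of $\Delta$ lies in $\{0\}\cup[c/8,\infty)$. Therefore the projection $Q$ onto the closed span of the $\xi_n^{ab}$ belongs to $P\ot\rev P$.

Let $v_+=(v,0)\in A_3$ and
$$w=\sqrt2\,Q(v_+\ot\rev{v_+})Q\in P\ot\rev P .$$
The operator $v1_{H_n}v^*$ is a projection of rank $2^n$ in $\LL(H_{n+1})$. Hence
$$\langle(v_+\ot\rev{v_+})\xi_n^{++},\xi_{n+1}^{++}\rangle=2^{-n/2}\,2^{-(n+1)/2}\,2^n=2^{-1/2}.$$
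So $w\xi_n^{++}=\xi_{n+1}^{++}$ for all $n$. As $v_+$ vanishes on $H^-$, $w$ is zero on the orthogonal complement of these vectors. Thus $w$ is a partial isometry and $w^*w-ww^*$ is the projection onto $\CC\xi_1^{++}$, whose class is therefore zero. This projection is equivalent to $q_+\ot\rev{q_+}$ in the subalgebra $(\K\oplus0)\ot\rev{(\K\oplus0)}=\K(H^+\ot\rev{H^+})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmKK}]
$(1)$. Let $\gamma\in KK(P,\CC)$ and let $\rev\gamma\in KK(\rev P,\CC)$ be the conjugate class. Their exterior product lies in $KK(P\ot\rev P,\CC)$, and Proposition \ref{PropSquare} gives
$$\langle\gamma,[q_+]\rangle^2=\langle\gamma\ot\rev\gamma,[q_+\ot\rev{q_+}]\rangle=0 .$$
So it suffices to find classes $\alpha_i\in KK(A_i,\CC)$ which agree on the edge algebras and satisfy $\langle\alpha_1,[q_+]\rangle=1$.

For $i=1,2$, the two coordinate representations of $A_i$ on $H$ are equal modulo $\K$. Let $\alpha_i$ be the class of this pair. Then $\alpha_1$ and $\alpha_2$ agree on $\widehat T_0$, they vanish on $\CC1$, and $\langle\alpha_1,[q_+]\rangle=1$. By split exactness,
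$$KK(A_3,\CC)=KK(J,\CC)\oplus KK(C^*(v)\oplus\CC1,\CC).$$
Let $\alpha_3=(\alpha_2|_J,0)$. It agrees with $\alpha_2$ on $J$ and on $\CC1$, hence on $J+\CC1$, again by split exactness.

$(2)$. Let $\mathbf A=A_1\oplus A_2\oplus A_3$, let $\mathbf B$ be the direct sum of the two edge algebras, and put $\delta=\sum_{e\in\Ed^+}([s_e]-[r_e])\in KK(\mathbf B,\mathbf A)$. Let $\pi:\mathbf A\to M_3(P)$ be the diagonal embedding. We have just found $\alpha\in KK(\mathbf A,\CC)$ which satisfies $\delta\ot_{\mathbf A}\alpha=0$ and is not in the image of $\pi^*$.

Let $C$ be the mapping cone of $\pi$ and $\kappa:C\to\mathbf A$ the canonical map. Then $\pi_*[\kappa]=0$. If the complex were exact we would have $[\kappa]=\eta\ot_{\mathbf B}\delta$ for some $\eta\in KK(C,\mathbf B)$, hence $\kappa^*\alpha=0$. But the Puppe sequence
$$KK(M_3(P),\CC)\xrightarrow{\pi^*}KK(\mathbf A,\CC)\xrightarrow{\kappa^*}KK(C,\CC)$$
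is exact \cite[Theorem 19.4.3]{Bl98}, so $\alpha$ would be in the image of $\pi^*$. This is a contradiction.
\end{proof}

\subsection{The case of E-theory}

By Thomsen's theorem, a counterexample in E-theory requires a non-nuclear $B$. Note that if $B\to A_2$ is a homotopy equivalence, then exactness of either Mayer--Vietoris sequence in E-theory for all separable $C$ forces $A_1\to A_1*_BA_2$ to be an E-equivalence, by the Yoneda lemma. So the next theorem shows that both sequences fail.

\begin{theorem}\label{ThmE}
There are unital inclusions $B\subset A_1,A_2$ of separable C*-algebras such that $B\to A_2$ is a homotopy equivalence but $A_1\to A_1*_BA_2$ is not an E-equivalence.
\end{theorem}

\begin{proof}
The group $\Gamma=SL_3(\Z)$ has property (T). Let $k\in C^*(\Gamma)$ be its Kazhdan projection, which acts in every representation as the projection onto the invariant vectors. Choose pairwise inequivalent finite dimensional irreducible representations $(\pi_n,L_n)_{n\geq1}$ of $\Gamma$. Let $U_g$ be the class of $(\pi_n(g))_n$ in $\prod\LL(L_n)/\bigoplus\LL(L_n)$, and let $X$ be the C*-algebra generated by the $U_g$. Put
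$$Q=(U\ot\rev U)(k)\in X\omax\rev X .$$
The natural map to the stably finite algebra $\prod\LL(L_n\ot\rev{L_n})/\bigoplus\LL(L_n\ot\rev{L_n})$ sends $Q$ to the class of a sequence of rank one projections. Hence $[Q]\neq0$ in $K_0(X\omax\rev X)$.

Represent $X$ faithfully and unitally on a Hilbert space $L$. We claim that no state of $\LL(L)$ is invariant under $\mathrm{Ad}\,U$. Otherwise $L\ot\rev L$ would have almost invariant vectors \cite[Theorem 5.1]{Be90}, hence a non-zero invariant vector, and $L$ would contain a finite dimensional irreducible representation $\sigma$ of $\Gamma$. But $(\pi_n\ot\rev\sigma)(k)=0$ for all $n$ with at most one exception, so $(U\ot\rev\sigma)(k)=0$. This contradiction proves the claim. By weak* compactness of the state space of $\LL(L)$, there is a separable C*-algebra $Y$ with $X\subset Y\subset\LL(L)$ which has no $\mathrm{Ad}\,U$-invariant state.

Define
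$$B=\{f\in C([0,1],X):f(0)\in\CC1\},\qquad A_2=\{f\in C([0,1],Y):f(0)\in\CC1\},$$
and $A_1=X\oplus B$, in which $B$ is embedded by $f\mapsto(f(1),f)$. The unital maps from $\CC$ to $B$ and to $A_2$ are homotopy equivalences, hence so is $B\to A_2$. Put $P=A_1*_BA_2$. Maximal tensor products preserve E-equivalences \cite{GHT00}, and $X\omax\rev X$ is a direct summand of $A_1\omax\rev X$. So it suffices to show that the image of $Q$ in $P\omax\rev X$ is zero.

Suppose not, and take a unit vector $\xi$ in the range of this image, in some faithful unital representation. Then $(U_g,0)\xi=\rev{U_g}{}^*\xi$ for all $g\in\Gamma$, where the unitaries $\rev{U_g}$ commute with $P$. In particular $(1,0)\xi=\xi$, so $f\xi=(f(1),0)\xi$ for $f\in B$. For the function $b_g(t)=tU_g$ of $B$ this gives $b_g\xi=\rev{U_g}{}^*\xi$. Taking $g=1$, we see that the vector state of $\xi$ on $A_2$ vanishes on the closure of $A_2(1-b_1)$, which is the kernel of evaluation at $1$. So this state has the form $a\mapsto\omega(a(1))$ for a state $\omega$ of $Y$. For $a\in A_2$ and $g\in\Gamma$,
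$$\omega(U_g^*a(1)U_g)=\langle ab_g\xi,b_g\xi\rangle=\langle a\rev{U_g}{}^*\xi,\rev{U_g}{}^*\xi\rangle=\omega(a(1)).$$
This contradicts the choice of $Y$.
\end{proof}

\section{Applications}

Consider two graphs of C*-algebras $(\Gr,A_p,B_e)$ and $(\Gr,A'_p,B'_e)$ over the same graph. Let $\nu_p:A_p\to A_p'$ and $\nu_e=\nu_{\rev e}:B_e\to B_e'$ be unital $*$-homomorphisms which intertwine the embeddings. They induce $\nu:P\to P'$. The naturality in Theorem \ref{ThmMain} and the Five Lemma give the following K-theoretic counterpart of \cite[Theorem 5.1]{FG18}, where compatible conditional expectations were required.

\begin{corollary}
If all the $\nu_p$ and $\nu_e$ induce isomorphisms in K-theory, then so does $\nu$.
\end{corollary}

The case of a single loop shows that K-theory is the only obstruction to making two embeddings conjugate without losing K-theory.

\begin{corollary}
Let $s,r:B\to A$ be unital embeddings. The following are equivalent.
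\begin{enumerate}
\item $s_*=r_*$ on $K_*(B)$.
\item There is a unital inclusion $A\subset A'$, injective on K-theory, such that $s$ and $r$ are unitarily equivalent in $A'$.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly $(2)$ implies $(1)$. Conversely let $A'$ be the full HNN extension. By Theorem \ref{ThmMain}, the kernel of $K_*(A)\to K_*(A')$ is the image of $s_*-r_*$.
\end{proof}

\begin{example}
If $A_1$ and $A_2$ have trivial K-theory then $K_*(A_1*_BA_2)\simeq K_{*+1}(B)$ for every common unital subalgebra $B$. This applies to any two unital embeddings of a C*-algebra in $\mathcal O_2$. For a II$_1$ factor $M\subset\LL(H)$, it shows that $\LL(H)*_M\LL(H)$ has $K_0=0$ and $K_1\simeq\mathbb R$.
\end{example}

\begin{corollary}
There are unital inclusions $\cB\subset\cA_1,\cA_2$ of separable nuclear C*-algebras satisfying the UCT such that $j:D\to S(\cA_1*_\cB\cA_2)$ is not a KK-equivalence and $\cA_1*_\cB\cA_2$ does not satisfy the UCT.
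\end{corollary}

\begin{proof}
Apply Proposition \ref{PropMorita} to the tree of Theorem \ref{ThmKK}. By Remark \ref{RmkAllC} and Theorem \ref{ThmKK}$(2)$, $j$ is not a KK-equivalence. It is an isomorphism in K-theory by Theorem \ref{ThmCone}, and $D$ satisfies the UCT by \eqref{EqExt}. A $*$-homomorphism between two algebras satisfying the UCT which is an isomorphism in K-theory is a KK-equivalence \cite{RS87}. Hence $\cA_1*_\cB\cA_2$ fails the UCT.
\end{proof}

\end{document}
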